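\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sk}{\mathcal S_{2,\infty}}
\newcommand{\ZA}{\mathbb Z[A^{\pm1}]}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\exc}{exc}

\title{On the Kauffman bracket skein module of non-Haken $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kauffman bracket skein module of every closed, oriented, irreducible, non-Haken $3$-manifold is finitely generated over $\ZA$. This establishes the finiteness direction of a conjecture of Detcherry, Kalfagianni, and Sikora. It follows that, when the character scheme of such a manifold is reduced, the dimension of its skein module over $\mathbb Q(A)$ is the number of its $SL(2,\mathbb C)$ characters. We first show that any compact family of measured laminations in a non-Haken manifold can be isotoped, continuously in the parameter, to have arbitrarily small area. We then turn these isotopies into skein relations that shorten every long link.
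\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kauffman bracket skein module $\Sk(M)$ of Przytycki \cite{Prz} and Turaev \cite{Tur} deforms the ring of $SL_2$ characters of $\pi_1(M)$ \cite{Bul,PS}. For closed $M$ it becomes finite dimensional over $\mathbb Q(A)$, by a theorem of Gunningham, Jordan, and Safronov \cite{GJS}; see also \cite{BD2}. Over $\ZA$ it can be much larger. Hoste and Przytycki found that it is finitely generated for lens spaces \cite{HP1} but not for $S^1\times S^2$ \cite{HP2}. Bakshi, Kim, Shi, and Wang \cite{BKSW} computed it for $(S^1\times S^2)\,\#\,(S^1\times S^2)$ and showed that its torsion does not even split off. It is natural to ask what in the topology of $M$ is responsible for such behaviour.

For character rings, the theory of Bass, Culler, and Shalen \cite{Bass,CS} shows that a failure of finiteness produces an essential surface. Przytycki proposed that essential surfaces also govern the skein module \cite[Problem 1.92]{Kirby}. Detcherry, Kalfagianni, and Sikora \cite{DKS1,DKS2} conjectured that the skein module of a closed manifold is finitely generated exactly when the manifold is irreducible and non-Haken. They verified this for Seifert manifolds, and proved finite generation for the non-Haken surgeries on the figure-eight knot. See \cite{BD1,Kal} for later discussions of the conjecture. We prove its finiteness direction in general.

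\begin{theorem}\label{main}
Let $M$ be a closed, oriented, irreducible $3$-manifold that contains no two-sided incompressible surface of positive genus. Then $\Sk(M)$ is a finitely generated $\ZA$-module.
\end{theorem}

The classical proof starts from a valuation on the character ring, and the skein module is not a ring. We work instead with all weights on the edges of a triangulation at once. Each weight defines a measured lamination. A descent argument, modelled on Tate's acyclicity theorem \cite{Tate} and on the finiteness criterion of Bieri and Strebel \cite{BS}, shows that a long link can be shortened if it can be isotoped nearly off every one of these laminations, \emph{continuously in the weight}. Most of our effort goes into this continuity. For a single lamination, the topology goes back to Floyd and Oertel \cite{FO}, Morgan and Shalen \cite{MS}, and Gabai and Oertel \cite{GO}.

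Section \ref{basics} collects definitions and the results we quote. In Section \ref{shrink} we shrink families of laminations, and in Section \ref{skein} we prove Theorem \ref{main}. Section \ref{conseq} gives consequences and Section \ref{future} lists what remains open. Five technical lemmas are proved in the Appendix.

\section{Basic definitions and properties}\label{basics}

\begin{definition}
The {\bf Kauffman bracket skein module} $\Sk(M)$ is the free $\ZA$-module on isotopy classes of framed links in $M$, modulo the relations $L_+=AL_0+A^{-1}L_\infty$ and $L\sqcup\bigcirc=-(A^2+A^{-2})L$.
\end{definition}

Throughout, $M$ is connected and as in Theorem \ref{main}. If $\pi_1(M)$ is cyclic, then $M$ is $S^3$ or a lens space by geometrisation, and \cite{HP1} applies. \emph{We therefore assume that $\pi_1(M)$ is not cyclic.} It suffices to prove finite generation over $R=\mathbb Z[A^{\pm1/2}]$.

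We use L\^e's stated skein modules \cite{Le}, in which tangles may end, with states $\pm$, on marked boundary intervals called {\bf marks}. Let $\cO=\cO_q(SL_2)$ over $R$. It has generators $a,b,c,d$ and relations
$$ab=qba,\quad ac=qca,\quad bd=qdb,\quad cd=qdc,\quad bc=cb,\quad ad-qbc=da-q^{-1}bc=1,$$
where $q=A^{\pm2}$ according to convention. Each mark gives a coaction of $\cO$. The words \emph{equivariant} and \emph{invariant} refer to all these coactions together. We write $\nabla(n)$ for the $n$-th quantum symmetric power of the standard comodule. Its tensor products with powers of $\nabla(1)$ have no higher cohomology \cite{APW}.

\begin{theorem}[\cite{Le,CL,LY,LS}]\label{stated}
Let $\Sigma$ be a connected punctured bordered surface with at least one mark.
\begin{enumerate}
\item Its stated skein algebra is Noetherian, with a basis of simple diagrams carrying increasing states. In the filtration by numbers of endpoints, a diagram with $n_i$ endpoints on the $i$-th mark contributes $\bigotimes_i\nabla(n_i)$.
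\item An arc joining two marks spans a copy of $\cO$. An essential loop at one mark spans the transmutation of $\cO$, which we call a {\bf loop algebra}.
\item Suppose that disjoint arcs and loops form a spine of $\Sigma$ whose vertices are the marks. Then multiplication is a linear isomorphism from the tensor product of their algebras to the stated skein algebra.
\end{enumerate}
\end{theorem}

An essential lamination is fully carried by an essential branched surface \cite{GO}. If the lamination is measured, this branched surface also carries a closed two-sided incompressible surface. We use this in the following form.

\begin{theorem}[\cite{FO,GO}]\label{GO}
A non-empty measured lamination in $M$ has a sphere leaf, a torus leaf bounding a solid torus, a reducible complementary region, or a complementary region containing a compressing disc or a monogon.
\end{theorem}

Here a monogon is an end-compressing disc. Its {\bf tail} is an infinite vertical strip in the $I$-bundle part of the region.

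\begin{theorem}[\cite{BMN,AN}]\label{harmonic}
Let $S$ be a smooth field of positive definite symmetric matrices on the closed unit disc. If $\operatorname{div}(S\nabla g)=0$ and $g$ restricts to a diffeomorphism of the unit circle, then $g$ is a diffeomorphism of the closed disc.
\end{theorem}

\section{Shrinking families of measured laminations}\label{shrink}

\subsection{Patterns and moves}
Fix a Riemannian metric on $M$ and a smooth semialgebraic triangulation with one vertex \cite{Mat}. Let $E$ be its set of edges and $K$ its $2$-skeleton. Choose a centre in each tetrahedron, and let $\pi$ be the radial retraction of the complement of the centres onto $K$. Identify each face with the closed unit disc by a semialgebraic bi-Lipschitz map, smooth away from the corners.

\begin{definition}
A {\bf pattern} $s$ consists of a finite atomless measure on each edge and, in each face, a measured family of disjoint arcs whose endpoints are distributed according to the edge measures. The arcs are drawn as Poincar\'e geodesics and form finitely many parallel bands. The {\bf weight} $|s|$ is the total measure of the edges. For $x,y$ on the boundary of a face, $d_s(x,y)$ is the measure of the arcs separating $x$ from $y$.
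\end{definition}

Patterns carry the weak topology. A {\bf family} is a continuous map from a compact polyhedron to the patterns, with a bounded number of bands. Coning from the centres gives a singular measured lamination $\hat s=\pi^*s$. Conversely, the {\bf restriction} of a lamination is the pattern obtained by keeping the arcs that it traces on the faces and discarding the traces that miss the edges. The area of a lamination is the integral of the areas of its leaves. Our goal in this section is the following theorem.

\begin{theorem}\label{area}
Let $s_y$ be a family of patterns whose edge measures are uniform on the middle thirds of the edges. For every $\varepsilon>0$ there is a continuous family of isotopies $h_{y,t}$ of $M$, starting at the identity and fixed near the centres, such that $h_{y,1}^*\hat s_y$ has area less than $\varepsilon$ for all $y$.
\end{theorem}

We sometimes subdivide the edges into finitely many {\bf segments}; by default each edge is one segment. A {\bf fold} is an arc with both ends in one segment of one side of a face. We use three {\bf moves}.
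\begin{itemize}
\item[(R)] Reparametrise the edges by increasing homeomorphisms.
\item[(C)] Choose a segment of a side, a strictly increasing continuous function $f$ on it, and $\ell\ge0$. Delete the folds $(x,y)$ there with $|f(x)-f(y)|\le\ell$. On every other side glued to that edge, join the arcs ending at $x$ and $y$.
\item[(E)] Choose a semialgebraic $C^1$ isotopy $h_u$, fixed near the centres, and a time $u$. Take the restriction of $h_u^*\hat s$.
\end{itemize}
After a change of edge coordinates, (C) is the move (E) that pushes a segment across a thin lune in a face.

A {\bf process} is a finite sequence of moves. Its data may depend continuously on a parameter, except that in (E) only the time varies. Trivial moves may be inserted freely, so processes that agree on the overlap of two parameter spaces can be glued. To {\bf ramp off} a process is to deform its moves to trivial ones, last move first; the reverse is to ramp it on. A process has {\bf distortion} at most $C$ if no stage of its ramp multiplies any weight by more than $C$. Semialgebraicity makes the distortion finite. Note that moves commute with scaling the measure, and that they act on each leaf independently of the others.

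\begin{definition}
A pattern $s'$ is a {\bf $\delta$-shadow} of $s$ if $s'(J)\le s(J)+\delta$ for every interval $J$ of an edge, and $d_{s'}\le d_s+\delta$ in every face.
\end{definition}

Patterns near $s$ are shadows of $s$. A shadow may also have many small folds.

\begin{lemma}\label{robust}
Moves are continuous. Given a family $s_y$, a process $\Pi_y$, and $\delta>0$, there is $\delta'>0$ such that $\Pi_y$ takes $\delta'$-shadows of $s_y$ to $\delta$-shadows of $\Pi_ys_y$.
\end{lemma}

On the boundary of a tetrahedron, the arcs of $s$ form finitely many parallel families of closed curves and finitely many minimal components. Cap the closed curves by disjoint discs, cone each minimal component to its own interior point, and split open the singular leaves. We call the result $\Lambda(s)$. We may also open gaps along other leaves. All gaps can be arbitrarily narrow, and each construction uses only a compact part of them.

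The {\bf complexity} of $s$ is
$$\lambda(s)=-\chi(\Lambda(s))+2\,(\text{transverse measure of the sphere leaves}),$$
where $\chi$ is the measured Euler characteristic, to which the cones contribute no $2$-cells. When the leaves are closed, this is the integral of $\max(0,-\chi)$ over the leaves. The same formula defines the complexity of any lamination built from finitely many product blocks.

\begin{lemma}\label{complexity}
Complexity is non-negative and lower semicontinuous. It does not increase under restriction or under moves.
\end{lemma}

A pattern is {\bf normal} if it has no folds and its measure is uniform on each segment. For a given subdivision, the normal patterns of bounded weight form a compact set.

\begin{lemma}\label{normal}
Fix a subdivision and $\delta>0$, and let $s_y$ be a family with $|s_y|\le W$ and $\lambda(s_y)\le r$. There is a process with the following properties.
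\begin{enumerate}
\item No stage of its ramp increases the measure of a segment or the distance $d$ between two endpoints of segments.
\item It takes each $s_y$ to a $\delta$-shadow of a normal pattern $z$ with $|z|\le W$ and $\lambda(z)\le r$. The quantities in (1) for $z$ exceed those for $s_y$ by at most $\delta$.
\item For the trivial subdivision, $z$ is within $\delta$ of a normal pattern $z_y$ that depends continuously on $y$.
\end{enumerate}
\end{lemma}

We say that a path of patterns $s_u$ can be {\bf followed} if, for every $\delta>0$, there is a path of processes $\Xi_u$, with $\Xi_0$ trivial, such that $\Xi_us_0$ is a $\delta$-shadow of $s_u$.

\begin{lemma}\label{follow}
Open gaps in $s$, and move $\Lambda(s)$ by a semialgebraic isotopy that keeps its cone points off $K$. The resulting path of restrictions can be followed.
\end{lemma}

\begin{lemma}\label{realise}
Let $s_y$ be as in Theorem \ref{area}, and let $\Pi_y$ be a process. There are isotopies as in that theorem for which the area of $h_{y,1}^*\hat s_y$ is uniformly as close as we wish to the area of $\widehat{\Pi_ys_y}$.
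\end{lemma}

The proofs of these five lemmas are in the Appendix. None of them uses the non-Haken hypothesis.

\subsection{Induction on the dimension of the family}
Let $Z$ be the compact convex set of normal patterns of weight one for the trivial subdivision.

\begin{definition}
A {\bf $k$-system of level $\varepsilon$} is a finite open cover $\{O_i\}$ of $Z$ together with a process $\Pi_p$ parametrised by the $k$-skeleton of its nerve. We require that $|\Pi_pz|<\varepsilon$ whenever $p$ lies in a simplex $\sigma$ and $z$ lies in $Z_\sigma=\overline{\bigcap_{i\in\sigma}O_i}$.
\end{definition}

A $(-1)$-system is just a cover. Given a $(k-1)$-system, a $k$-simplex $\sigma$ of its nerve, and a pattern $s$, put
$$\omega_\sigma(s)=\inf\ \max_{p\in\sigma}|\Pi_ps|,$$
where the infimum runs over all extensions of $\Pi$ from $\partial\sigma$ to $\sigma$. There is always the {\bf cone extension}, which ramps $\Pi$ off towards the centre of $\sigma$. By Lemma \ref{robust}, an extension that shows $\omega_\sigma(s)<c$ does so for all sufficiently close shadows of $s$. In particular, $\omega_\sigma$ is upper semicontinuous.

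\begin{lemma}\label{round}
Consider a $(k-1)$-system of level $\varepsilon$, and let $c>\varepsilon W$. Suppose that $\omega_\sigma(z)<c$ whenever $z/|z|\in Z_\sigma$, $|z|\le W$, and $\lambda(z)\le r$. Then every family of dimension at most $k$, weight at most $W$, and complexity at most $r$ admits a process that brings all its weights below $c$. The distortion is bounded independently of the family.
\end{lemma}

\begin{proof}
Let $C$ bound the distortion of the system and its cone extensions, and put $a=c/4C$. By compactness, finitely many extensions serve all close shadows of the patterns $z$ in the hypothesis with $|z|\ge a/2$.

Apply Lemma \ref{normal} with small $\delta$, and triangulate the parameter space finely. To each vertex $y$ near $\{|z_y|\ge a\}$ assign a set $O_i$ containing a ball of fixed radius about $z_y/|z_y|$. This defines a simplicial map to the nerve, along which we pull back $\Pi$. On a simplex that maps onto a $k$-simplex, use the cone extension if $|z_y|\le3a$ throughout, and otherwise use one of the chosen extensions. Ramp this process off as $|z_y|$ decreases from $2a$ to $a$.
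\end{proof}

\begin{proposition}\label{induction}
The following hold for every $k\ge-1$.
\begin{enumerate}
\item There are $k$-systems of every positive level.
\item There is $C_k\ge1$ such that every family of dimension at most $k$ and weight at most $W$ admits processes making its weights arbitrarily small, with weights at most $C_kW$ along their ramps.
\end{enumerate}
\end{proposition}

The case $k=-1$ is empty. Assume the case $k-1$. Fix $0<\theta\le1/2$ and a $(k-1)$-system $\Pi$ of level $\varepsilon<\theta/2C_{k-1}$. We shall show that
\begin{equation}\label{goal}
\omega_\sigma(z)<\theta\qquad\text{for all $k$-simplices $\sigma$ and all } z\in Z_\sigma.
\end{equation}
This implies the case $k$. For (1), map the nerve of a sufficiently fine cover to the given nerve, and use on each $k$-simplex an extension valid on its open sets. For (2), take $\theta=1/2$ and halve the weights repeatedly by Lemma \ref{round}.

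Suppose that \eqref{goal} fails. Among the pairs with $\omega_\sigma(z)\ge\theta$, semicontinuity gives one that maximises $\omega_\sigma(z)/\lambda(z)\in(0,\infty]$. Fix this pair, and write $\omega=\omega_\sigma$ and $c=\omega(z)$. Call a pattern $s$ {\bf admissible} if $|\Pi_ps|<\varepsilon$ on $\partial\sigma$, and {\bf good} if $\omega(s)<c$. Thus $z$ is admissible but not good.

If a path of admissible patterns can be followed and ends at a good pattern, then it starts at a good pattern. Indeed, we use $\Pi_p\Xi_u$ on a collar of $\partial\sigma$, and inside the collar we precede the given extension by $\Xi_1$. The next two lemmas give further ways to recognise good patterns.

\begin{lemma}\label{gain}
An admissible pattern $s$ with $\lambda(s)<\lambda(z)$ is good.
\end{lemma}

\begin{proof}
Put $\mu=c/\lambda(z)$. By maximality and scaling, $\omega_{\sigma'}(z')\le\max(\theta|z'|,\mu\lambda(z'))$ whenever $z'/|z'|\in Z_{\sigma'}$.

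By induction, a process $\Theta$ brings the weights of $\Pi_ps$, $p\in\partial\sigma$, below any given $\varepsilon'$. Take the cone extension, and add an outer collar on which $\Theta$ is ramped on. Applied to $s$, this gives a $k$-dimensional family of complexity at most $\lambda(s)$, whose weight is bounded independently of $\varepsilon'$.

Since $\mu\lambda(s)<c$, a bounded number of applications of Lemma \ref{round} gives a process $\Psi$ that brings its weights below $c$. The distortion of $\Psi$ is at most a constant $C'$ independent of $\varepsilon'$. On two further collars, ramp off $\Psi$ and then $\Theta$. The weights there are at most $C'\varepsilon'$ and $C_{k-1}\varepsilon$, which are both less than $c$ for small $\varepsilon'$.
\end{proof}

\begin{lemma}\label{cage}
Let $s$ be admissible, and let $\Omega$ be a ball or solid torus whose boundary misses $\Lambda(s)$. Let $s'$ consist of the leaves outside $\Omega$. If $s'$ is good, then so is $s$.
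\end{lemma}

\begin{proof}
Add to $\Lambda(s)$ a product family of copies of $\partial\Omega$, which we call layers. Choose their total measure $t$ so small that the restriction $s^+$ is still admissible. By induction, choose $\Theta$ with $|\Theta_p\Pi_ps^+|<\min(t,c)$ on $\partial\sigma$. For each $p$, the process $\Theta_p\Pi_p$ then erases a set of layers of positive measure completely.

We claim that a process which erases a layer also erases everything inside it. The layer divides $K$ into an inside and an outside, and each component of the inside has cyclic image in $\pi_1(M)$. A move pulls this division back by a map homotopic in $M$ to the inclusion, and then removes closed curves from the faces. This preserves the condition on fundamental groups, and arcs that were inside stay inside. Once the layer is erased, $K$ lies on one side. It is the outside because $\pi_1(M)$ is not cyclic. This proves the claim.

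Now shrink the leaves inside the layers towards a core graph of $\Omega$ that contains the cone points and misses the edges. This gives a path $s_u$ from $s$ to $s'$, which can be followed by Lemma \ref{follow}. The layers do not move, so the claim gives $\Theta_p\Pi_ps_u=\Theta_p\Pi_ps'$ for all $u$. On three successive collars of $\partial\sigma$, ramp on $\Theta$, follow $s_u$, and ramp off $\Theta$. Then use an extension for $s'$. All weights remain below $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{induction}]
Choose $\delta$ so that all $\delta$-shadows of $z$ are admissible. Subdivide the edges into segments of $z$-measure at most $\delta/10$. Define the excess
$$\exc(s)=\sum_J\bigl(s(J)-z(J)\bigr)_++\sum_{x,y}\bigl(d_s(x,y)-d_z(x,y)\bigr)_+,$$
where $J$ runs over the segments and $x,y$ over their endpoints in each face. Put $G(s)=|s|+(10/\delta)\exc(s)$, so that $G(z)=1$. If $G(s)\le2$, then $s$ is a $\delta$-shadow of $z$ and hence admissible.

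Among the normal patterns for this subdivision that are not good and have complexity at most $\lambda(z)$, choose $s$ minimising $G$. It exists by semicontinuity, and it is not empty. By compactness and Lemma \ref{normal}, \emph{every} pattern $s'$ with $\lambda(s')\le\lambda(z)$ and $G(s')<G(s)$ is good. We show that $s$ is good too.

If $\Lambda(s)$ has a cone point, its link is a minimal lamination on a sphere. By an index count, some complementary disc of the link has one cusp, and this disc is a monogon. Otherwise Theorem \ref{GO} applies. Hence one of the following cases occurs.

\smallskip\noindent{\bf Case I:} A ball or solid torus, with boundary missing $\Lambda(s)$, contains leaves of positive measure.

Deleting these leaves lowers $G$, so $s$ is good by Lemma \ref{cage}. This case covers reducible complementary regions. Closed leaves lie in product families, in which we may open a gap. The case therefore also covers sphere leaves, tori bounding solid tori, and tori with a compressing disc in a complementary region. We assume from now on that it does not occur.

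\smallskip\noindent{\bf Case II:} There is a monogon.

The $I$-bundle containing its tail meets the edges in infinitely many gaps. Given $n$, divert the tail, beyond a fixed compact part, so that it passes through $n$ of them. Push the adjacent leaves, to a small transverse depth $t$, across the monogon and along the tail past these gaps. This removes measure $2t$ from an edge at each gap.

The new sheets along the tail are thin vertical strips that miss the edges. Beyond the fixed compact part, they can also be kept off the finitely many geodesics that realise the distances in $\exc$. Throughout the isotopy, the weight and the excess therefore grow by at most $Ct$, with $C$ independent of $n$. For large $n$ and then small $t$, we have an admissible path ending at a pattern with smaller $G$. By Lemma \ref{follow}, $s$ is good.

\smallskip\noindent{\bf Case III:} There is a compressing disc $D$.

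Holonomy preserves the measure, so $\partial D$ is parallel to a closed curve $c_u$ in the leaf at each small depth $u$. Shrink the curves $c_u$, $0<u<t$, across $D$ to a thin neck inside a tetrahedron. Along the way $G$ grows by at most $Ct$. The final pattern $s_1$ is also the restriction of the lamination $\Lambda'$ obtained by compressing these curves. If $\lambda(s_1)<\lambda(s)$, then $s_1$ is good by Lemma \ref{gain}, and so is $s$.

Suppose otherwise. Compression raises $\chi$ by $2t$, so the spheres of $\Lambda'$ have measure at least $t$. Each contains a compression cap, and the caps have total measure $2t$. Thus the spheres with at most two caps have measure at least $t/2$.

Given $n$, each of these spheres meets the edges more than $n$ times once $t$ is small. Indeed, paths of bounded length have only finitely many holonomies $x\mapsto\pm x+\text{const}$. A bounded neighbourhood of $c_u$ in its leaf is then a copy of the corresponding neighbourhood of $\partial D$, and it contains no other curve $c_{u'}$. A bounded sphere with one cap would make $\partial D$ inessential. One with two caps would make the leaf a torus, as in Case I.

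Lemma \ref{cage} lets us delete finitely many product families of these spheres, together with the contents of the balls they bound. We can lower the weight in this way by at least $nt/3$. For large $n$ the result has smaller $G$ than $s$. Hence $s_1$ is good, and so is $s$.

\smallskip
In each case we have a contradiction, which proves \eqref{goal}.
\end{proof}

The area of $\hat s$ is at most a constant times $|s|$. Theorem \ref{area} therefore follows from Proposition \ref{induction}(2) and Lemma \ref{realise}.

\section{The Kauffman bracket skein module of a non-Haken manifold}\label{skein}

Let $H$ be a regular neighbourhood of the $1$-skeleton. Let $F_n\subset\Sk(M)\otimes R$ be spanned by the links in $H$ that run over each $1$-handle at most $n$ times. Since $H$ is a thickened surface, $F_n$ is spanned by finitely many multicurves. These modules exhaust the skein module. We shall prove that $F_n=F_{n-1}$ for large $n$.

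\subsection{A stated skein module and its resolution}
Choose a small ball $D_0$ near a centre, on a ray from that centre to the vertex. For each $e\in E$, take an arc that runs from $D_0$ along this ray, along $e$, and back. Make these arcs disjoint. The complement $Y$ of $D_0$ and of thin tubes around the arcs is a handlebody of genus $|E|$.

Put a mark on $\partial D_0$ beside each end of each tube, and add $2|E|$ further marks. Let $\Sigma_0$ be $\partial D_0$ with the ends of the tubes removed, and with one more disc removed whose boundary carries all the marks. Let $\Sigma\subset\partial Y$ be $\Sigma_0$ together with one band along each tube. Denote the stated skein algebras of $\Sigma_0$ and $\Sigma$ by $B_0\subset B$. Denote the stated skein module of $Y$ by $V$.

The bands span commuting copies of $\cO$, and multiplication identifies $B_0\otimes\cO^{\otimes E}$ with $B$. Let $U\subset B_0$ be the tensor product of the loop algebras of one meridian of each tube, based at the adjacent mark. By Theorem \ref{stated}, $B_0$ is free over $U$. The counit makes $R$ a $U$-module.

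\begin{lemma}\label{resolution}
The module $V$ has a finite equivariant resolution by modules $P_j=B\otimes W_j$. Here $W_0=R$, and each $W_j$ is a finite sum of tensor products of standard comodules.
\end{lemma}

\begin{proof}
The handlebody $Y$ is obtained from $\Sigma\times I$ by attaching $2$-handles along $|E|$ meridians of $Y$ and along the $|E|$ unmarked boundary circles. Base these curves at the extra marks, and let $U'$ be the tensor product of their loop algebras. Handle sliding gives $V=B\otimes_{U'}R$, and $B$ is free over $U'$. It suffices to resolve $R$ over one loop algebra.

Equivariant modules over a loop algebra are the same as Yetter--Drinfeld modules over $\cO$ \cite{Maj}. We use the resolution of ranks $1,4,4,1$ of Collins, H\"artel, and Thom \cite{CHT}, made equivariant by Bichon \cite{Bic}. Since they work over $\mathbb C$, we check exactness over $R$, using right modules.

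Let $u=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The first differential sends a matrix of generators $e=(e_{ij})$ to $u-1$. The next four generators map to the entries of
$$e\,u^{-1}+\begin{pmatrix}e_{22}&-q^{-1}e_{12}\\-qe_{21}&e_{11}\end{pmatrix}.$$
Both sets of generators span comodules isomorphic to $\nabla(1)^{\otimes2}$.

The elements $b,c$ form a normal regular sequence with quotient $R[a^{\pm1}]$. Hence the Koszul complex of $a-1,b,c$ is exact over $R$; compare \cite{HK}. Its syzygies are
$$k_1=e_{12}(a-q^{-1})-q^{-1}e_{11}b,\quad k_2=e_{21}(a-q^{-1})-q^{-1}e_{11}c,\quad k_3=e_{12}c-e_{21}b,$$
with the single relation $k_1c-k_2b=k_3(qa-q^{-1})$. The $(1,1)$ entry of our matrix eliminates $e_{22}$. The other entries then become $k_1$, $-qk_2d-q^2k_3c$, and $k_1c+q^{-1}k_3$. They generate all syzygies because $b\cO+d\cO=\cO$. Their module of relations is isomorphic to $\{x:bx\in d\cO\}=d\cO$, which is free of rank one. Its generator spans its part of lowest degree, and is therefore invariant.
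\end{proof}

\subsection{Localising along the edges}
For $m\in\mathbb Z^E$, let $B_m$ be the $B_0$-span of the monomials of degree at most $m_e$ in the $e$-th copy of $\cO$. Put $V_m=B_m\cdot\varnothing$. A tangle that crosses the $2$-cell dual to each edge $e$ at most $m_e$ times lies in $V_m$. To see this, push the crossing strands onto the bands and cut them at the marks.

Let $\mathbf B=\bigoplus_mB_m$ be the Rees algebra. The Rees algebra of one band is $\cO_q(M_2)[t]/(\det_q-t^2)$, where $a,b,c,d,t$ have degree one. A {\bf chart} $I$ is a choice of a non-empty subset of $\{a,b,c,d\}$ for each edge. An element of a graded $\mathbf B$-module is {\bf torsion} if $\mathbf B_k$ kills it for some $k\ge0$.

\begin{lemma}\label{cech}
The algebra $\mathbf B$ is Noetherian, and each chart generates an Ore set. Let $\check C$ be the product over the edges of the \v Cech complexes of these localisations. Then $\mathbf B\to\check C(\mathbf B)$ is a quasi-isomorphism in every degree $m\ge0$, and its cone has torsion cohomology.
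\end{lemma}

\begin{proof}
Let $u$ be a generator of a band, and let $x\in B_0$ be a weight vector. The height exchange relation expresses $ux$ as a unit multiple of $xu$ plus terms $x'u'$. In each such term the states of $u$ have moved in a fixed direction, and the weight of $x$ has moved in the opposite direction inside a subcomodule of finite rank. Ordering the generators by their states gives a filtration whose associated graded algebra is a quotient of an iterated skew polynomial ring over $B_0$. Thus $\mathbf B$ is Noetherian.

The same relation, together with $ad-da\in Rbc$, shows that each element is killed by a product of operators $y\mapsto uy-\xi yu$ with $\xi\in R^\times$. This gives the Ore condition.

For one band, the augmented \v Cech complex of the normal elements $b,c$ has only top cohomology. This cohomology is filtered with quotients $R[a,d]\,b^{-i}c^{-j}t^l$, where $i,j>0$ and $l\in\{0,1\}$. Hence the augmented complex of $a,b,c,d$ has only top cohomology, which is free over $R$ and lies in negative degrees. Now tensor over the edges and with $B_0$.
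\end{proof}

Let $\Delta=\{w\in\mathbb R_{\ge0}^E:\sum w_e=1\}$, and fix a rational triangulation of it. For a simplex $\tau$ and an integer $c$, put
$$J_\tau(c)=\{m\in\mathbb Z^E:\langle w,m\rangle\le c\text{ for all }w\in\tau\},\qquad 
\mathbf V^\tau(c)=\bigoplus_{k\in\mathbb Z^E}V\Big/\sum_{m\in J_\tau(c)}V_{k+m}.$$
Let $V^\tau(c)\subset V$ consist of the elements whose class in degree zero of $\mathbf V^\tau(c)$ is torsion. It is an equivariant $B_0$-submodule, and it grows when $\tau$ is replaced by a face.

We write $\holim_\tau$ for the total complex of cochains on flags $\tau_0>\dots>\tau_j$, with values in the term indexed by $\tau_j$. We compute $R\otimes^{\mathbb L}_U-$ by the bar complex. The following descent statement is the main algebraic step.

\begin{proposition}\label{descent}
There is a constant $c_0$, depending only on the triangulations, with the following property. Let $c\ge c_0$, and let $L$ be a link in $Y$ that is the boundary of an invariant chain in
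$$\holim_\tau\ R\otimes_U^{\mathbb L}\bigl(V/V^\tau(c)\bigr).$$
Then $L\in F_{c+c_0}$.
\end{proposition}

\begin{proof}
For an equivariant graded module $\mathbf N$, let $\mathcal C(\mathbf N)$ be the degree zero part of the cone of the map from its derived torsion to $\mathbf N$. This is a complex of equivariant $B_0$-modules. Equivariant injectives remain injective when the coaction is forgotten, because they are summands of coinduced modules and $\mathbf B$ is Noetherian. Lemma \ref{cech} therefore shows that the cohomology of $\mathcal C(\mathbf N)$ is computed by the bounded complex $\check C(\mathbf N)_0$. Put
$$\mathcal Y(c)=\holim_\tau\mathcal C(\mathbf V^\tau(c)).$$
The natural map $V\to\mathcal Y(c)$ factors through $\holim_\tau V/V^\tau(c)$.

\smallskip\noindent{\bf Step 1: free modules.}
We claim that the same construction, applied to $B$ in place of $V$, gives $B/B_{(c,\dots,c)}$ for $c\ge0$. In a chart, the filtration of $B[I^{-1}]$ is a tensor product of one filtration for each edge, with flat graded pieces. So we may compute the homotopy limit one degree $m$ at a time.

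The simplices $\tau$ with $m\notin J_\tau(c)$ are those meeting the convex set $\{w\in\Delta:\langle w,m\rangle>c\}$. They form a contractible poset if some $m_e>c$, and the empty poset otherwise. The homotopy limit is thus $B[I^{-1}]/B[I^{-1}]_{(c,\dots,c)}$. Lemma \ref{cech} now proves the claim.

\smallskip\noindent{\bf Step 2: comparison with the resolution.}
Let $c_1$ bound the degrees of the differentials of $P_\bullet$. Let $\mathcal X(c)$ be the complex whose $j$-th term is $P_j$ modulo its part of degree at most $c-jc_1$ in every edge. For large $c$, Step 1 gives a map $\mathcal X(c)\to\mathcal Y(c)$.

Fix $\tau$ and $I$, and filter $B[I^{-1}]$ by the modules $\sum_{m\in J_\tau(c)}B[I^{-1}]_m$. The Rees ring of this filtration is Noetherian. Indeed, choose one inverted generator for each edge. Their monomials commute and normalise the Noetherian ring $\mathbf B[I^{-1}]_0$. The Rees ring is generated over that ring by the monomials indexed by the finitely generated monoid $\{(m,c):m\in J_\tau(c)\}$.

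Consequently, a cycle of filtration $c$ in the exact complex $P_\bullet[I^{-1}]\to V[I^{-1}]$ bounds in filtration $c+\text{const}$. There are finitely many pairs $(\tau,I)$. Hence raising $c$ by a constant induces zero on the cohomology of the fibre of $\mathcal X(c)\to\mathcal Y(c)$.

This cohomology lies in a fixed finite range of degrees. A composite of sufficiently many such maps is therefore zero in the derived category of equivariant $B_0$-modules. It follows that, for a suitable $c_0$, the natural map $V\simeq P_\bullet\to\mathcal X(c+c_0)$ factors through $\mathcal Y(c)$ in that category.

\smallskip\noindent{\bf Step 3: invariants.}
Apply $R\otimes_U^{\mathbb L}-$ and then derived invariants. By the hypothesis and Step 2, the class of $L$ vanishes in the result for $\mathcal X(c+c_0)$.

The terms of $\mathcal X(c+c_0)$ are free over $U$. The module $\overline B=R\otimes_UB$ is the stated skein module of a handlebody, filtered by intersection with discs dual to the edges. By Theorem \ref{stated}(1), its filtered pieces and their quotients have filtrations by tensor products of the $\nabla(n)$. They are acyclic, and remain so after tensoring with $W_j$. Derived invariants may thus be computed term by term.

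Represent $L$ by a link in $\Sigma\times I$. In $\overline B$, it is then the sum of an invariant of degree at most $c+c_0$ in every edge and the boundary of an invariant of $\overline B\otimes W_1$. Theorem \ref{stated}(1) shows that the first invariant is a combination of closed links, so its image lies in $F_{c+c_0}$. Likewise, the second is a combination of tangles with two endpoints on one of the extra marks. Its boundary is a combination of handle sliding relations, which vanish in $M$.
\end{proof}

\subsection{Laminations bound the filtration}
For $w\in\Delta$, let $s(w)$ be the pattern with measure $w_e$ spread uniformly over the middle third of $e$. In a face satisfying the triangle inequalities it has no folds. In any other face, the surplus on the longest side forms one band of folds between the other two bands. The distance $d_{s(w)}$ between the ends of a side $e$ is
$$\min(w_e,\ w_{e'}+w_{e''}),$$
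where $e',e''$ are the other two sides. We require the triangulation of $\Delta$ to be compatible with the hyperplanes $w_e=w_{e'}+w_{e''}$.

\begin{lemma}\label{ptolemy}
Let $T$ be a stated tangle in $Y$ whose transverse measure with respect to $\hat s(w)$ is at most $c$ for every $w\in\tau$. Then $T\in V^\tau(c+1)$.
\end{lemma}

\begin{proof}
A {\bf wall} is a triangle spanned by a centre and an edge of its tetrahedron. The walls cut $M$ into regions, one over each face. There is no transverse measure near the vertex or near the rays to it, and we regard this neighbourhood as the corners of the regions. Put $T$ in general position, increasing its measure by less than one. Suppose that it crosses the walls at $e$ in $k_e$ points away from the corners.

Multiply $T$ by $k_e$ parallel arcs along each edge $e$, with arbitrary states. Stack them close to the edge, with as many in each wall as there are crossing points. Draw the outermost arc of a wall along a ray to one of its crossing points. This does not change its measure.

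The skein relation expresses the two adjacent strands in terms of their two reconnections. In either reconnection, each half of the arc is joined to one side of $T$, and can be pushed off the wall to that side. Repeat with the next arc. We obtain a combination of tangles that meet the walls only in the corners. Each has measure at most $c+1+\langle w,k\rangle$.

Project the part in each region to its face and resolve the crossings. This does not increase the measure, and it leaves disjoint arcs between corners. Retract the arcs that return to their own corner. Push every other arc onto the side $e$ joining its corners, or onto $e'\cup e''$, whichever has the smaller weight. This choice is the same throughout $\tau$, and the weight chosen is at most the measure of the arc. Each resulting tangle lies in some $V_m$ with $\langle w,m-k\rangle\le c+1$ on $\tau$.
\end{proof}

We can now prove the main theorem.

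\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{area} to the family $s(w)$, with a small $\varepsilon$. Take $D_0$ in the neighbourhood fixed by the isotopies. Away from the centres, $\hat s(w)$ has bounded density and depends continuously on the point and on $w$, apart from a closed null set for each $w$. Triangulate $\Delta$ so finely that, on each simplex $\tau$, one continuous function $f_\tau$ on $H$ bounds the densities of all $h_{p,1}^*\hat s(w)$ with $p,w\in\tau$, and $\int_Hf_\tau<2\varepsilon$. These choices do not involve $n$.

Let $L$ be one of the multicurves spanning $F_n$. We may position it in $H$ so that
\begin{equation}\label{spread}
\int_Lf\,ds\le Cn\int_Hf+o(n)
\end{equation}
uniformly for $f\ge0$ in a prescribed compact set of continuous functions. The constant $C$ depends only on $H$. Indeed, $L$ runs through a bounded number of rectangles of the surface. Space its strands evenly in each rectangle. Give them independent uniform heights at the ends of the rectangles, and interpolate linearly. The law of large numbers then gives \eqref{spread}.

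Put $L_x=h_x(L)$ for $x\in\Delta\times[0,1]$. For $p,w\in\tau$ and large $n$, the link $L_{(p,1)}$ has $\hat s(w)$-measure at most $3C\varepsilon n$. We convert this family of links into a chain.

Triangulate $\Delta\times[0,1]$ finely, refining the prisms over the barycentric subdivision of $\Delta$. For each simplex $\beta$, choose tubes $N_\beta$ around our $|E|$ arcs whose boundaries are transverse to $L_x$ for all $x\in\beta$. Sard's theorem lets us take their radii in disjoint subintervals of $[\rho,2\rho]$, increasing with $\dim\beta$. The tubes removed in the definition of $Y$ are much thinner.

By \eqref{spread}, the length of $L_{(p,1)}$ inside the tubes of radius $2\rho$ is $O(\rho^2n)$. Fix $\rho$ small. By averaging over the radius, we may then assume that $L_x$ meets $\partial N_\beta$ in at most $\varepsilon n$ points when $\beta\subset\Delta\times\{1\}$.

Let $G_\beta$ be the stated skein module of $N_\beta\cap Y$, with one mark on each tube and with the endpoints $L_x\cap\partial N_\beta$. It is independent of $x\in\beta$. Each component of $N_\beta\cap Y$ is a thickened annulus. Leading the endpoints to the marks gives $G_\beta\cong U\otimes W_\beta$, where $W_\beta$ is the stated skein module of the filled tubes, a tensor product of standard comodules. Thus the bar complex $R\otimes_U^{\mathbb L}G_\beta$ is an equivariantly split resolution of $W_\beta$.

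Gluing on pieces of $L_x$ gives compatible $U$-linear maps $G_{\beta'}\to G_\beta\to V$ for $\beta'<\beta$. The tangles $L_x\cap N_\beta$ give compatible invariant vectors in the $W_\beta$. Lift these vectors at the vertices. By exactness and induction on dimension, we obtain invariant chains $g_\beta$ of degree $\dim\beta$ whose boundaries are the alternating sums of the images of the $g_{\beta'}$. Over $\Delta\times\{0\}$, we use the tangles of $L$ at the vertices and zero in higher degrees.

The result is a chain map from the simplicial chains of $\Delta\times[0,1]$ to the invariants of $R\otimes^{\mathbb L}_UV$. Suppose that $\beta\subset\tau\times\{1\}$. The image of $G_\beta$ is generated over $U$ by the part of $L_x$ outside $N_\beta$, with its ends led along the tubes to the marks. Each end adds measure at most one. By Lemma \ref{ptolemy}, this image lies in $V^\tau(c)$, where $c=\lceil(3C+1)\varepsilon n\rceil+1$.

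Assign to each flag of simplices of $\Delta$ the image of the prism over its barycentric simplex. The top of each prism vanishes in the corresponding quotient, and the bottoms give $L$. So this is an invariant chain with boundary $L$, as required by Proposition \ref{descent}. We conclude that $L\in F_{c+c_0}$. If $(3C+1)\varepsilon<1/2$, then $F_n=F_{n-1}$ for all large $n$.
\end{proof}

\section{Dimension and torsion}\label{conseq}

Let $\mathcal X(M)$ be the $SL(2,\mathbb C)$ character scheme of $M$, and let $X(M)$ be its set of points. Detcherry, Kalfagianni, and Sikora proved the following bounds whenever the skein module is finitely generated over $\mathbb Q[A^{\pm1}]$ \cite[Theorem 1.1]{DKS1}. Theorem \ref{main} verifies that hypothesis for every non-Haken manifold.

\begin{corollary}
Let $M$ be closed, oriented, irreducible, and non-Haken. Then
$$|X(M)|\le\dim_{\mathbb Q(A)}\bigl(\Sk(M)\otimes\mathbb Q(A)\bigr)\le\dim_{\mathbb C}\mathbb C[\mathcal X(M)].$$
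In particular, the dimension equals $|X(M)|$ if $\mathcal X(M)$ is reduced.
\end{corollary}

A finitely generated module over a Noetherian domain is generically free. This gives a second consequence.

\begin{corollary}
For such $M$ there is a non-zero $f\in\ZA$ that annihilates all the torsion of $\Sk(M)$ and for which $\Sk(M)[f^{-1}]$ is free of finite rank. The skein module at $A=\zeta$ therefore has the generic dimension for all but finitely many $\zeta\in\mathbb C^*$, roots of unity included.
\end{corollary}

\section{Future directions}\label{future}

We have not proved the converse of Theorem \ref{main}, nor Przytycki's conjecture that the skein module of a non-Haken manifold has no torsion. The latter is now a question about a finitely presented module. Our compactness arguments give no explicit $n$ for which $F_n$ is the whole skein module, and an effective bound would be useful for computations. It would also be interesting to extend Theorem \ref{area} to Haken manifolds, where one expects a family of laminations to shrink onto essential ones. This might explain how each essential surface contributes to skein modules such as the one computed in \cite{BKSW}.

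\section{Appendix}

\subsection{Proof of Lemma \ref{robust}}
The move (R) is clear, and (C) reduces to (E). Almost every arc of the outcome of (E) is a finite chain of pieces of cones. These pieces are transverse at their ends and are joined by the pairings of $s$. When the edges are parametrised by measure, weak convergence of patterns is convergence in measure of these pairings. For measure-preserving maps, such convergence passes to composites and to first return maps. Hence the arcs of the outcome, and also their lengths before straightening, vary continuously in measure. Semialgebraicity bounds the number of bands.

For the second assertion, compactness reduces us to a sequence of $\delta_n$-shadows $s_n$ of one pattern $s$, with $\delta_n\to0$ and with convergent times. Let $\nu$ be a limit of the measures of arcs of $s_n$ on the space of geodesics with distinct ends. For an arc $(x,y)$ of $s$ we have $d_s(x,y)=0$, so almost no geodesic of $\nu$ crosses it. The endpoints of $\nu$ are distributed by a measure bounded by the edge measure of $s$. Therefore $\nu$ is bounded by the measure of arcs of $s$.

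Let $\gamma_n\to\gamma$ be paths in $K$ from a fixed semialgebraic family. We claim that their transverse measures satisfy
$$\limsup s_n(\gamma_n)\le s(\gamma).$$
These paths meet each geodesic a bounded number of times, so small neighbourhoods of finitely many points contribute little. Elsewhere $\gamma$ either lies in an open face or runs monotonically along an edge. In a face, it is transverse to almost every arc, and we use the bound on $\nu$. Along an edge, $\gamma_n$ crosses an arc at most once for each nearby endpoint, and we use the bound on the edge measures.

The edge measures of the outcome are transverse measures of such paths. Its distances $d$ are infima of such transverse measures. The required inequalities follow.\qed

\subsection{Proof of Lemma \ref{complexity}}
A leaf has a cell structure whose vertices are its points on the edges. If $x$ lies on an edge of degree $v$, put
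$$\kappa(x)=1-\frac v2+\sum\frac1{\ell}.$$
The sum runs over the $v$ curves through $x$ on the boundaries of tetrahedra, and $\ell\le\infty$ is the number of arcs in the curve. Then $\chi=\int\kappa$.

Approximate the vector of band widths by rational vectors in the smallest rational subspace containing it. The approximants have closed leaves. All integral relations among the widths persist, so leaf balls of any fixed radius are unchanged outside a set of small measure. New closed curves and new spheres are therefore large and contribute little. Hence the complexities of the approximants converge to $\lambda(s)$, and $\lambda(s)\ge0$. The same applies to any lamination built from finitely many blocks.

Let $S$ be a finite union of intervals of edges, and let $|\partial S|$ be the measure of the arcs with exactly one end in $S$. Then
\begin{equation}\label{subsurface}
-\int_S\kappa\le\lambda(s)+2|\partial S|.
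\end{equation}
By approximation it suffices to check this on a closed leaf. The sum of $\kappa$ over $S$ differs by at most $|\partial S|$ from the Euler characteristic of a neighbourhood of the subcomplex spanned by $S$. This neighbourhood has at most $|\partial S|$ boundary circles, and capping them does not increase the genus.

Now suppose that averages of patterns of complexity at most $r$ converge weakly to a pattern $z$. We claim that $\lambda(z)\le r$. The sphere leaves of $z$ form an open set. Let $S$ be the complement of finitely many product families of spheres that carry almost all of this set. The average of $|\partial S|$ tends to zero. Closed curves of a given combinatorial type converge to closed curves of $z$, so the upper limit of the average of $\int_S\kappa$ is at most its value for $z$. The claim now follows from \eqref{subsurface}. In particular, $\lambda$ is lower semicontinuous.

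Restricting a closed surface amounts to compressing it and discarding components, which does not increase complexity. The general case follows by rational approximation, continuity of restriction, and lower semicontinuity.\qed

\subsection{Proof of Lemma \ref{normal}}
We run Haken's normalisation at a bounded speed and then average over time. Fix a small $\eta>0$ and put $\epsilon=\eta^2$. At the start of a {\bf round}, let $f$ be the cumulative measure along each edge, and call $|f(x)-f(y)|$ the span of $(x,y)$. During the round, visit each segment of each side once, and cancel its folds of span at most $2\epsilon$. At the end of the proof we perturb these functions to be strictly increasing.

Call the pairs cancelled in a round its caps. They do not cross, and the caps over any one point have measure at most $\epsilon$. New arcs are chains of old arcs and caps. So the distances before and after the round satisfy
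\begin{equation}\label{caps}
d'(x,y)\le d(x,y)+(\text{measure of the caps over $x$ or $y$}).
\end{equation}
No cap lies over a surviving point or an endpoint of a segment. This proves (1).

Fix a segment $J$ of a side. The height $h(x)=\inf_{y\notin J}d(x,y)$ is the measure of the folds over $x$. By \eqref{caps}, a round raises the height of a surviving point by at most $\epsilon$. Call a fold {\bf light} if its span is at most $4\epsilon$, and {\bf heavy} otherwise.

A round cancels at least half of the interval under a light fold. If it did not, some fold there would survive the round. Just before $J$ is visited, that fold would lie over surviving folds enclosing arbitrarily little surviving measure. These enclose less than $2\epsilon$ of cancelled measure, so they have span less than $2\epsilon$ and are cancelled, a contradiction.

Put $\Phi=\int_Je^{h/\eta}$, and let $\Phi_l$ and $\Phi_h$ be the contributions of the ends of light and heavy folds. The heavy folds form a forest under nesting. The path from a root to a tip of height $h$ contributes at most $2\eta e^{h/\eta}$ to $\Phi_h$. Under that tip lies light measure at least $4\epsilon$, at height at least $h$. Hence $\Phi_h\le\Phi_l/2\eta$.

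Heights under a light fold vary by at most $2\epsilon$. The cancelled points therefore contribute at least
$$\tfrac12e^{-2\eta}\Phi_l\ge\eta(1-4\eta)(\Phi-W)$$
to $\Phi$. After the round we have
$$\Phi'\le e^\eta\bigl(\Phi-\eta(1-4\eta)(\Phi-W)\bigr)\le e^{4\eta^2}\Phi+2\eta W.$$

A round that starts with a heavy fold removes weight at least $2\epsilon$. So one of the first $n_0=\lceil W/2\epsilon\rceil+1$ rounds starts with no heavy fold, and then $\Phi\le e^{2\eta}W$. For the next $2n_0$ rounds it follows that $\Phi\le C/\eta$, with $C$ depending only on $W$. A point of height $h$ forces $\Phi\ge2\eta(e^{h/\eta}-1)$. For small $\eta$, all heights in rounds $n_0,\dots,2n_0$ are thus at most $h_0=3\eta\log(1/\eta)$.

In these rounds the heavy measure is at most $h_0/2\epsilon$ times the light measure. Each round therefore cancels at least the fraction $\epsilon/(2\epsilon+h_0)$ of the measure of the ends of folds on $J$. Stop after $n_0+T$ rounds, where $T=\lceil\sqrt{h_0}/\epsilon\rceil$. Let $\bar s$ be the average of the last $T$ patterns, regarded as measures on pairs of points.

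The folds of $\bar s$ have measure $O(\sqrt{h_0})$. By \eqref{caps}, an arc of one of these patterns is crossed by measure at most $2T\epsilon$ of any later one. The final pattern has edge measures at most those of $\bar s$, and distances at most those of $\bar s$ plus $2T\epsilon$. Finish with a move (R) that makes the edge measures of $\bar s$ uniform on each segment, up to an error $\eta$.

As $\eta\to0$, every weak limit $z$ of such averages has uniform edge measures on the segments, no folds, and no crossings. It is therefore a normal pattern, and the final patterns are arbitrarily close shadows of it. The claim in the preceding proof gives $\lambda(z)\le r$. This proves (2) for small $\eta$. For (3), take the point of the convex cone of normal weight vectors nearest to the weight vector of $\bar s$.\qed

\subsection{Proof of Lemma \ref{follow}}
Moves (R) approximate the opening of gaps. Near each centre, an isotopy pulls the cones of $\hat s$ apart, leaving thin nested tubes that connect them to the centre. The result agrees with $\Lambda(s)$ outside an arbitrarily thin neighbourhood of a finite graph. Now perform the given isotopy, modified by pushing the centres along thin tubes so that they stay fixed. At every time, the moved $\hat s$ agrees with the moved $\Lambda(s)$ outside a thin neighbourhood of a graph. In a generic one-parameter family, this graph misses the vertex and meets $K$ in finitely many points.

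Use this isotopy as a move (E). Follow it by a move (C) on each edge, with a small threshold that is still large compared with the thickness of the tubes. We ramp on these cancellations first.

An edge interval met by the tubes is cut off, in each adjacent face, by a short path of small measure that avoids the tubes. All but a small measure of the arcs from this interval are therefore short folds, and they are cancelled. Paths between other boundary points can be diverted around the tubes at small cost. By \eqref{caps}, the outcome is a $\delta$-shadow of the required restriction.\qed

\subsection{Proof of Lemma \ref{realise}}
Regard a lamination as a measure on the bundle of tangent planes, with the weak topology. Area is continuous in this topology, and so is the action of diffeomorphisms. Approximations by isotopy can therefore be composed, provided that we choose the last one first. By continuity of the moves, we may use piecewise linear edge coordinates at each stage. The laminations then have bounded density on the faces. It suffices to approximate one move (E), followed by a change of edge coordinates.

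Apply the isotopy of the move. Then shrink most of each tetrahedron radially towards its centre, stretching a thin collar of its boundary over the rest. The shrunken part has area tending to zero. Almost every leaf is transverse to $K$, and the leaves have uniformly bounded semialgebraic complexity in each cell. So the lamination converges, uniformly in the parameter, to the cone over its trace on $K$.

It remains to straighten the arcs of this trace in each face, and to shrink its other leaves. We use a continuous version of Tutte's spring embedding \cite{Tutte}. Let $\mu$ be the length measure of the trace, and let a prime denote the derivative along its leaves. Let $\phi$ be a diffeomorphism of the boundary circle that approximates the desired edge coordinates. For $t>0$, let $g_t$ minimise
$$\int|g'|^2\,d\mu+t\int|\nabla g|^2$$
among maps of the disc to $\mathbb R^2$ with boundary values $\phi$. Denote the minimum by $e_t$.

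Define $\xi$ on an arc of length $\ell$ from $x$ to $y$ to be $(\phi(y)-\phi(x))/\ell$. Put $\xi=0$ on the leaves that miss the boundary. For every smooth competitor $g$,
\begin{equation}\label{energy}
\int|g'|^2\,d\mu=\int|\xi|^2\,d\mu+\int|g'-\xi|^2\,d\mu.
\end{equation}

We claim that $e_t\to\int|\xi|^2d\mu$ as $t\to0$. By the Euler--Lagrange equation, a weak limit $\xi_0$ of the $g_t'$ is constant along leaves. The boundary values force $\xi_0=\xi$ on arcs. Fix a smooth extension $g_0$ of $\phi$. Testing the equation against $g_t-g_0$ shows that $e_t\to\int\langle\xi_0,g_0'\rangle\,d\mu$. The leaves that miss the boundary contribute zero to this integral, since the flow along them preserves a finite measure. This proves the claim.

The limit is continuous in the parameter, because the arcs and their lengths vary continuously in measure. By Dini's theorem the convergence is uniform.

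Fix a small $t$ and mollify the coefficients of the energy. They are bounded semialgebraic functions of bounded complexity, so the mollifications converge in $L^2$ uniformly in the parameter. Hence the minimisers converge uniformly in $W^{1,2}$. By Theorem \ref{harmonic}, the new minimisers are diffeomorphisms, and they depend continuously on the parameter. Linear interpolation of the coefficients and of the boundary angle joins them to the identity. By \eqref{energy}, they carry the trace as close as we wish to the family of straight chords with the same endpoints.

A smooth approximation of the map from the Klein model to the Poincar\'e model turns these chords into the required geodesics. Cut off the face diffeomorphisms in thin collars of the edges and the vertex, keeping their derivatives bounded. This changes lengths arbitrarily little, and the diffeomorphisms now extend to isotopies of $M$ fixed near the centres. A second radial shrinking completes the proof.\qed

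\end{document}
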